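\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\Cobf}{\mathsf{Cobf}}
\newcommand{\Mfd}{\mathsf{Mfd}^{\partial,d}_{\Delta}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\bF}{\mathbf F}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
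\title{Higher cut-and-paste invariants of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all homotopy groups of the topologized scissors congruence $K$-theory of oriented $d$-manifolds, and of the cobordism category with free boundary, in terms of three invariants: the boundary, the Becker--Gottlieb transfer and the signature. For odd $d$, the first two are complete invariants in every degree. For even $d\geq 8$, the three are complete up to a finite group annihilated by $4$. This group is nonzero in degree one when $d$ is divisible by $4$. The main input is a realization theorem for odd-dimensional fibers: if $n\geq 7$ is odd and $x\in\pi_kMTSO(n)$ has signature zero, then $4x$ is represented by a bundle of closed $n$-manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Invariants of manifold bundles that are additive under gluing are governed by the oriented cobordism category $\Cob_d$, and hence, by the theorem of Galatius, Madsen, Tillmann and Weiss \cite{GMTW}, by the Thom spectrum $MTSO(d)$. There are many such invariants. Few of them survive if we also ask that they forget how the pieces were glued. For a single closed oriented manifold, Karras, Kreck, Neumann and Ossa \cite{KKNO} showed that only the Euler characteristic and the signature remain. For manifolds with boundary, the boundary itself is the one further invariant, and the resulting group $SK_d^\partial$ is $\pi_0$ of a $K$-theory spectrum \cite{HMMRS, CKMZ}.

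Merling, Raptis and Semikina \cite{MRS} introduced a topologized version $K^\square(\Mfd)$ of this spectrum, which is sensitive to bundles of manifolds. They constructed a map
\[
f_d\colon \Omega B\Cobf_d\longrightarrow K^\square(\Mfd)
\]
from the category of cobordisms with free boundary components. They proved that $f_d$ is an isomorphism on $\pi_0$, where both sides are $SK^\partial_d$, and asked whether it is an equivalence. Their theorem computes as well as compares, and we are concerned here with extending the computation to all degrees.

\medskip
\noindent\textbf{Question.} \emph{Are the boundary, the Euler characteristic and the signature still complete invariants of the higher groups $K_k^\square(\Mfd)$?}
\medskip

To state the answer, write $\MT(n)=MTSO(n)$ and
\[
\bF(n)=\bigvee_N\Sigma^\infty_+B\Diff^+(N),
\]
where $N$ ranges over the closed connected oriented $n$-manifolds. Let $\alpha\colon\bF(n)\to\MT(n)$ be the parametrized Pontryagin--Thom map, and let $\beta\colon\Sigma^\infty_+BSO(n+1)\to\MT(n)$ be its value on the universal linear sphere bundle. The boundary of a bundle of $d$-manifolds lies in $\pi_k\bF(d-1)$. The role of the Euler characteristic is played by the Becker--Gottlieb transfer, which lies in $\pi_k^s(BSO(d)_+)$.

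\begin{thm}\label{main}
Let $d\geq2$ and $k\geq0$. The map $f_d$ is an isomorphism on $\pi_k$, and there is an exact sequence
\[
0\to C_k(d)\to K_k^\square(\Mfd)\xrightarrow{(\partial,\chi)}\pi_k\bF(d-1)\oplus\pi_k^s(BSO(d)_+)\xrightarrow{\alpha-\beta}\pi_k\MT(d-1)
\]
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d$ is odd, then $C_k(d)=0$ and the last map is surjective.
\item If $d$ is even, the signature defines a homomorphism $C_k(d)\to\Z$, which is nonzero exactly when $d\geq4$ and $4\mid d+k$. Its kernel $T_k(d)$ is finite. If $d\geq8$, then $4\,T_k(d)=0$.
\item If $4\mid d$, then $T_1(d)$ surjects onto $\Z/2$.
\end{enumerate}
\end{thm}

So the answer is yes in odd dimensions. In even dimensions $d\geq 8$ it is yes up to a factor of $4$, uniformly in $d$ and $k$. By (iii), the factor cannot be removed altogether. For closed fibers, the theorem gives the following family version of the theorem of \cite{KKNO}.

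\begin{cor}\label{closed}
Let $E$ and $E'$ be oriented bundles of closed $d$-manifolds over closed stably framed $k$-manifolds, with the same transfer in $\pi_k^s(BSO(d)_+)$. If $d\geq 3$ is odd, then $[E]=[E']$ in $K_k^\square(\Mfd)$. If $d\geq 8$ is even and the total spaces have the same signature, then $4[E]=4[E']$.
\end{cor}

The comparison and the exact sequence are the soft part of Theorem~\ref{main}. They identify $C_k(d)$ with the group of classes in $\pi_{k+1}\MT(d-1)$ modulo those represented by bundles. For odd $d$ this group vanishes by the work of Galatius and Randal-Williams. For even $d$ the fibers are odd-dimensional, and most of the paper is devoted to the following theorem.

\begin{thm}\label{real}
Let $n\geq7$ be odd and $k\geq1$. If $x\in\pi_k\MT(n)$ has signature zero, then $4x$ is the class of a smooth oriented bundle of closed $n$-manifolds over a closed stably framed $k$-manifold.
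\end{thm}

The signature condition is necessary. We do not determine the groups $T_k(d)$ exactly, and we do not know whether $4$ can be lowered to $2$. For $d=2,4,6$ we prove no bound on $T_k(d)$ beyond finiteness.

\subsection{Related work}
The rational form of Theorem~\ref{real} is due to Ebert \cite{Eb11}, in all odd dimensions, and it is the source of the finiteness statement in Theorem~\ref{main}(ii). For $k=1$, Theorem~\ref{real} is closely related to Neumann's theorem on fibering over the circle within a bordism class \cite{Neu}. The use of stable homology to realize classes by even-dimensional bundles follows \cite{GRWd}. Comparisons of squares $K$-theory with $S_\bullet$-constructions and with span categories are studied abstractly in \cite{CS, RS}.

Our proof of Theorem~\ref{real} draws on several earlier ideas. The surgery move of Section~\ref{sec:long} is adapted from \cite[\S5]{GRW14}. Lagrangian subspaces were introduced as the condition for surgery on the objects of odd-dimensional cobordism categories by Hebestreit and Perlmutter \cite{HP}, in the highly connected setting. The splitting of a manifold along a Lagrangian goes back to Winkelnkemper \cite{Win}. The calculations of hermitian $K$-groups that we use are those of Berrick--Karoubi \cite{BK} and Calm\`es et al.\ \cite{CDH}.

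\subsection{Outline}
In Section~\ref{sec:comp} we compare scissors congruence $K$-theory with the cobordism category, derive the exact sequence, and settle the odd-dimensional case. In Section~\ref{sec:long} we set up a surgery move, which is then applied twice. In Section~\ref{sec:lag} it turns even-dimensional bundles with a Lagrangian into odd-dimensional bundles. In Section~\ref{sec:gw} it produces Lagrangians from a condition in Grothendieck--Witt theory. In Section~\ref{sec:proof} we prove Theorem~\ref{real} and Theorem~\ref{main}(ii). Section~\ref{sec:k1} proves Theorem~\ref{main}(iii) by means of the de Rham invariant.

\section{Comparison with the cobordism category}\label{sec:comp}

Manifolds are smooth and oriented, and compact unless they are called long. A bar denotes the opposite orientation. The \emph{moduli space} of a type of geometric object is the realization of the simplicial groupoid of bundles of such objects over the simplices $\Delta^m$. Simplicial spaces are built from constructions on these groupoids, and their realizations are homotopy colimits. We suppress contractible choices of collars.

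\subsection{Recollections on Madsen--Tillmann spectra}
An element of $\pi_k\MT(n)$ is a bordism class of closed $(n+k)$-manifolds $E$ with an oriented vector bundle $V$ of rank $n$ and a stable isomorphism $TE\cong V\oplus\epsilon^k$. Its \emph{signature} is that of $E$. The group $\pi_k\MT(n)$ is finitely generated, and rationally it is $H_{n+k}(BSO(n);\Q)$. A bundle of closed $n$-manifolds over a closed stably framed $k$-manifold defines an element, with $V$ the vertical tangent bundle. These elements form the subgroup
\[
R_k(n)=\alpha_*\pi_k\bF(n)\subseteq\pi_k\MT(n).
\]
We have $R_0(n)=\pi_0\MT(n)$, this group being $SKK_n$ \cite{Eb13}. There is a cofiber sequence \cite[\S3]{GMTW}
\begin{equation}\label{gen}
\MT(n+1)\xrightarrow{t}\Sigma^\infty_+BSO(n+1)\xrightarrow{\beta}\MT(n)\xrightarrow{s}\Sigma\MT(n+1).
\end{equation}
The map $s$ replaces $V$ by $V\oplus\epsilon$. On the class of a bundle, $t$ is the Becker--Gottlieb transfer followed by the classifying map of $V$.

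The equivalence $B\Cob_n\simeq\Omega^{\infty-1}\MT(n)$ of \cite{GMTW} is one of infinite loop spaces for disjoint union \cite{Ng}. On connected objects it restricts to $s\alpha$. We also need the following result, in which $W_{g,1}$ is $\#^g(S^q\times S^q)$ with an open disc removed.

\begin{thm}[{\cite[Theorem 1.5]{GRW17}}]\label{grw}
Let $q\geq1$, let $M$ be a closed $2q$-manifold whose tangent map $M\to BSO(2q)$ is $q$-connected, and put $N=M-\inter D^{2q}$. The Pontryagin--Thom maps, suitably translated, give an acyclic map
\[
\hocolim_g B\Diff_\partial(N\natural W_{g,1})\longrightarrow\Omega^\infty_0\MT(2q).
\]
\end{thm}

A nullbordant such $M$ is obtained by surgery on $S^{2q}$ below the middle dimension.

\begin{lemma}\label{bordism}
Let $\hocolim_iX_i\to T$ be a homology equivalence from a mapping telescope. Suppose that $T\to\Omega^\infty\MT(n)$ restricts, on each component of each $X_i$, to a translate of the Pontryagin--Thom map of a bundle of closed manifolds. Then $\pi_kT$ maps into $R_k(n)$ for $k\geq1$.
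\end{lemma}
\begin{proof}
A homology equivalence is an isomorphism on framed bordism. So a map $S^k\to T$ is framed bordant to a map $Y\to X_i$, and the two have the same image in $\pi_k\MT(n)$. A translation by $c\in\pi_0\MT(n)=R_0(n)$ changes this image by the class of a trivial bundle.
\end{proof}

\begin{cor}\label{even}
If $n\geq2$ is even, then $R_k(n)=\pi_k\MT(n)$ for all $k\geq0$. \qed
\end{cor}

\subsection{Passing to complements}
An \emph{$SK$-embedding} is an embedding of $d$-manifolds that sends each boundary component onto a boundary component or into the interior. Let $X_{p,r}$ be the moduli space of $p\times r$ grids of pushout squares of $SK$-embeddings. Then
\[
K^\square(\Mfd)\simeq\Omega|X_{\bullet,\bullet}|.
\]
Indeed, the definition in \cite[\S2]{MRS} uses sets of grids of bundles over $\Delta^m$, with bundle maps to the universal oriented bundle. Passing from sets to groupoids does not change the realization \cite[Lemma 1.6.5]{Wal}, and the space of bundle maps inducing a given orientation is contractible. In the same way, we regard the nerves $N_\bullet\Cob_d\subset N_\bullet\Cobf_d$ as semisimplicial moduli spaces. The objects of $\Cobf_d$ are closed $(d-1)$-manifolds, and a morphism may have \emph{free} boundary components besides its source and target.

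\begin{lemma}\label{collar}
Let $S$ be a closed $(d-1)$-manifold. Let $\mc K_\bullet$ be a nonempty semisimplicial moduli space of chains $V_0\subset\dots\subset V_r$ of $d$-manifolds, each having $S$ as part of its boundary and possibly carrying markings of other boundary components. The faces omit terms. Suppose that any unmarked collar $S\times[0,1]\subset V_0$, with $S\times\{1\}$ interior, may be placed in front of any chain. Then $|\mc K_\bullet|$ is contractible.
\end{lemma}
\begin{proof}
Let $\mc K'_r$ be the moduli space of chains with such a collar. The space of collars is contractible, so $|\mc K'_\bullet|\to|\mc K_\bullet|$ is an equivalence. The maps $\mc K'_r\to\mc K_{r+1}$ that place the collar in front extend this equivalence over the cone on $|\mc K'_\bullet|$.
\end{proof}

Let $\mc S_p$ be the moduli space of $d$-manifolds $W$ with the following data:
\begin{itemize}
\item a decomposition $W=W_1\cup\dots\cup W_p$ along disjoint closed interior hypersurfaces, each component of which separates two pieces with different labels;
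\item a partition of the components of $\partial W$ into incoming and outgoing ones.
\end{itemize}
Pieces may be empty. We give the label $0$ to the outside of the incoming boundary, and the label $p+1$ to the outside of the outgoing boundary. The inner faces merge consecutive labels. The face $d_0$ deletes $W_1$ and declares the new boundary incoming, while $d_p$ deletes $W_p$ and declares the new boundary outgoing. Degeneracies insert empty pieces.

A row $M_0\subset\dots\subset M_p$ of $SK$-embeddings determines a point of $\mc S_p$. Here $W_i$ is the closure of $M_i-M_{i-1}$, and the incoming boundary is $W\cap M_0$. Pushout squares induce diffeomorphisms of these complements, so we get a map $|X_{\bullet,\bullet}|\to|\mc S_\bullet|$.

\begin{prop}\label{sdot}
This map is an equivalence.
\end{prop}
\begin{proof}
Fix $W\in\mc S_p$ with incoming boundary $S$. A row with complement $W$ is obtained by gluing $W$ to a manifold $M_0$ that has $S$ as part of its boundary. A map of such rows which consists of pushout squares and fixes $W$ is the same as an $SK$-embedding of the initial terms relative to $S$. The homotopy fiber of $|X_{p,\bullet}|\to\mc S_p$ is therefore contractible by Lemma~\ref{collar}.
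\end{proof}

\subsection{Dividing the cobordism category by its objects}
Let $\mc M$ be the moduli space of closed $(d-1)$-manifolds. Under disjoint union it is the free $E_\infty$-space on the connected ones, so its group completion is $\Omega^\infty\bF(d-1)$.

Put $\mc N_p=\mc S_p\times\mc M$, and think of the second factor as a hypersurface that separates the labels $0$ and $p+1$. Accordingly, $d_0$ adds to this factor the outgoing boundary components lying in $W_1$, and $d_p$ adds the incoming ones lying in $W_p$. Each hypersurface is oriented as the boundary of the side with the smaller label. The simplicial space $\mc N_\bullet$ is the nerve of the category whose morphisms are cobordisms on some components and formal identities on the others. Its simplices in which all hypersurfaces separate consecutive labels form $N_\bullet\Cob_d$.

Similarly, put $\mc N^f_p=N_p\Cobf_d\times\mc M$, where $d_0$ adds the free boundary of the first cobordism to the second factor. Declaring free boundary to be outgoing gives maps
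\[
N_\bullet\Cob_d\longrightarrow\mc N^f_\bullet\longrightarrow\mc N_\bullet.
\]
On vertices the second map is $(M,F)\mapsto M\sqcup F$. It is equivariant for the actions of $\mc M$ on the second factors, and its homotopy orbits form a map $u\colon N_\bullet\Cobf_d\to\mc S_\bullet$.

\begin{lemma}\label{thmA}
The maps $B\Cob_d\to|\mc N^f_\bullet|$ and $B\Cob_d\to|\mc N_\bullet|$ are equivalences.
\end{lemma}
\begin{proof}
Let $\mc X$ be $\mc N^f$ or $\mc N$. Let $\mc Z_{p,r}\subset\mc X_{p+r+1}$ consist of the chains
\[
x_0\to\dots\to x_p\to y_0\to\dots\to y_r
\]
whose first $p+1$ vertices span a simplex of $N_\bullet\Cob_d$. When $\mc X=\mc N$, we also require that $x_p\to y_0$ has no formal identity component. This is a bi-semisimplicial space with projections to $N_p\Cob_d$ and to $\mc X_r$.

The homotopy fiber of $|\mc Z_{p,\bullet}|\to N_p\Cob_d$ is the realization of the space of chains formed by the composites $x_p\to y_i$. It is contractible by Lemma~\ref{collar} with $S=x_p$. The homotopy fiber of $|\mc Z_{\bullet,r}|\to\mc X_r$ is formed by the composites $x_i\to y_0$. It is contractible by the same lemma, with the order reversed and with $S$ the closed manifold underlying $y_0$. So both projections are equivalences. The decomposition $\Delta^{p+r+1}=\Delta^p*\Delta^r$ gives a homotopy between the two resulting maps $|\mc Z_{\bullet,\bullet}|\to|\mc X_\bullet|$.
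\end{proof}

\begin{prop}\label{fiber}
The map $f_d$ is a weak equivalence, and there is a fiber sequence of infinite loop spaces
\[
K^\square(\Mfd)\xrightarrow{\partial}\Omega^\infty\bF(d-1)\xrightarrow{s\alpha}\Omega^{\infty-1}\MT(d).
\]
It extends to the left by the restriction of $f_d$ to $\Omega B\Cob_d\simeq\Omega^\infty\MT(d)$.
\end{prop}
\begin{proof}
By Lemma~\ref{thmA}, $|\mc N^f_\bullet|\to|\mc N_\bullet|$ is an equivalence. Taking homotopy orbits, so is $|u|$.

We compare $u$ with $f_d$. In \cite[\S4]{MRS}, the map $f_d$ is defined on the edgewise subdivision of the nerve of the $\varepsilon$-collared cobordisms. It sends a string $W_m\cdots W_0W_1'\cdots W_m'$ to a grid whose top row consists of the manifolds $W_0\cup W'_1\cup\dots\cup W'_i$, enlarged by unit cylinders. The cylinder at the target of each term is mapped onto the $\varepsilon$-collar of the next cobordism. The complements in this row are thus $W_1',\dots,W_m'$, with the dividing hypersurfaces displaced along the collars. Formal identities give empty pieces. Shrinking all cylinders and displacements to length zero is compatible with the simplicial operators. It is a homotopy from the composite of $f_d$ with the map of Proposition~\ref{sdot} to the composite of the last-vertex equivalence with $u$. Every homotopy class comes from some $\varepsilon$, so $f_d$ is a weak equivalence.

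Finally, the homotopy orbit space $|\mc S_\bullet|$ is the cofiber of the map of $E_\infty$-spaces $\mc M\to|\mc N_\bullet|\simeq B\Cob_d$. Since $B\Cob_d$ is grouplike, this is the cofiber in connective spectra of the map $s\alpha\colon\bF(d-1)\to\tau_{\geq0}\Sigma\MT(d)$. Taking loops gives the fiber sequence.
\end{proof}

\subsection{The exact sequence}\label{sec:exact}
By \eqref{gen}, the fiber of $s\alpha$ is the homotopy pullback of
\[
\bF(d-1)\xrightarrow{\alpha}\MT(d-1)\xleftarrow{\beta}\Sigma^\infty_+BSO(d).
\]
Let $\partial$ and $\chi$ be the two projections. A manifold $W$ is an edge of $\mc N_\bullet$ from $\varnothing$ to $\partial W$, so $\partial$ records the boundary, up to a sign convention. On the image of $\pi_k\MT(d)$ we have $\partial=0$ and $\chi=t$.

Since $\beta$ factors through $\alpha$, the Mayer--Vietoris sequence of the pullback is the exact sequence of Theorem~\ref{main}, with
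\begin{equation}\label{C}
C_k(d)=\pi_{k+1}\MT(d-1)/R_{k+1}(d-1).
\end{equation}
This group is included in $K_k^\square(\Mfd)$ by $s$ followed by $f_d$. Part (i) of the theorem now follows from Corollary~\ref{even}.

\section{Surgery on long families}\label{sec:long}

\subsection{The idea of the construction}
A class in $\pi_*B\Cob_m$ is a family of $m$-manifolds with a proper height function. Suppose that, locally in the base, we can find levels diffeomorphic to one fixed manifold. Cutting along them lifts the class to the classifying space of a monoid. If this monoid is homotopy commutative, the group completion theorem produces bundles.

To create such a level, we insert a thin slab that performs a surgery and immediately undoes it. The slab is brought in from infinite height. Slabs chosen over different open sets must be able to pass each other, so their supports must be disjoint. In both applications the work lies in finding enough disjoint supports.

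\subsection{Long families and cuts}\label{sec:cuts}
For an $(m-1)$-manifold $P$, let $\mc E(P)$ be the moduli space of cobordisms from $P$ to $P$ that are products along $\partial P$. It is a monoid under composition. Gluing on a cylinder on $\overline P$ gives a functor to $\Cob_m$, and hence a map $B\mc E(P)\to\Omega^{\infty-1}\MT(m)$. On each component of $\mc E(P)$, the adjoint of this map is a translate of the Pontryagin--Thom map of a bundle of closed manifolds.

A \emph{long family} over a compact manifold $Y$ is a submersion $\pi\colon W\to Y$ with oriented $m$-dimensional fibers, together with a height function $h\colon W\to\R$ such that $(\pi,h)$ is proper. We require the fiberwise boundary to be $Y\times\R\times\partial P$, with $h$ the projection there. After gluing on $Y\times\R\times\overline P$, the family defines a map $Y\to\Omega^{\infty-1}\MT(m)$. We call its homotopy class the \emph{class} of the family. It is a concordance invariant \cite[\S3]{GMTW}.

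A \emph{cut} is an open set $O\subset Y$, a number $b$ that is a fiberwise regular value of $h$ over $O$, and a trivialization of the level $h=b$ as $O\times P$ relative to the boundary. Finitely many cuts with distinct heights, whose domains cover $Y$, define a cocycle with values in $\mc E(P)$. They therefore lift the class of the family to $B\mc E(P)$. Conversely, every map $Y\to B\mc E(P)$ arises in this way, from a family that is cylindrical near its cuts. This is the cocycle description of classifying spaces \cite[\S4.1]{MW}, \cite[\S4]{GMTW}. It applies equally when the cuts, and the pieces between them, carry local systems that are compatible with composition.

\subsection{Slabs}
Let $Z$ be an $m$-dimensional cobordism from $Q$ to $Q'$ which is a product along $\partial Q$. Give it a height function that is standard near its boundary. The \emph{slab} of $Z$ over an interval $J$ consists of $Z$ over the first third of $J$, a cylinder on $Q'$ over the middle third, and the mirror image of $Z$ over the last third. If $Q$ is a codimension zero submanifold of $X$, we \emph{insert} the slab in $\R\times X$ by substituting it for $J\times Q$.

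\begin{lemma}\label{slab}
Let $X\to Y$ be a bundle of $(m-1)$-manifolds with trivialized boundary, and let $\{O_v\}$ be a finite open cover of $Y$. For each $v$, suppose given a cobordism $Z_v$ from $Q_v$ as above, an oriented fiberwise embedding $O_v\times Q_v\to\inter X$, and a bounded open interval $I_v$. Assume that the embeddings have disjoint images and that the intervals are disjoint.

Then $\R\times X$ is concordant to a long family with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The fiber over $y$ is obtained by inserting the slab of $Z_v$, for some of the $v$ with $y\in O_v$, over a closed interval $J_v(y)\subset(\inf I_v,\infty)$. The intervals vary smoothly, and slabs disappear only by moving to $+\infty$.
\item For every $y$ there are an index $v$ and a number $b\in I_v$ which lies in the open middle third of $J_v(y)$ and in no other $J_w(y)$.
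\end{enumerate}
\end{lemma}

We call a number $b$ as in (b) a \emph{good level of type $v$}. Being a good level is an open condition on $(y,b)$.

\begin{proof}
Choose smooth functions $\rho_v\colon Y\to[0,2]$ supported in $O_v$, such that at each point one of them equals $2$. Let $r$ be the number of indices. Take $\varepsilon>0$ less than the length of every $I_v$, and $0<\delta<\varepsilon/3r$. Choose smooth functions $\kappa$ and $\ell$ on $(0,2]$ as follows. The function $\kappa\geq0$ vanishes on $[1,2]$ and tends to $\infty$ at $0$. The function $\ell$ equals $\delta$ on $(0,1]$ and then increases to $\ell(2)=\varepsilon$.

Where $\rho_v>0$, let $J_v$ have length $\ell(\rho_v)$, and center at distance $\kappa(\rho_v)$ above the midpoint of $I_v$. The slabs have disjoint supports, so they can be inserted simultaneously. The result is a long family, since near a zero of $\rho_v$ that slab leaves every bounded range of heights. Replacing $\rho_v$ by $\tau\rho_v$ for $\tau\in[0,1]$ gives the concordance.

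Given $y$, choose $v$ with $\rho_v(y)=2$. Every other $J_w(y)$ either lies in $I_w$ or has length $\delta$. These intervals cannot cover the open middle third of $J_v(y)$.
\end{proof}

\subsection{Choosing compatible surgery data}
Suppose given a set of \emph{data} $v$, each defined on an open subset of $Y$. Suppose also given a symmetric relation $v\sim w$ of \emph{compatibility at $y$}, which for each pair holds on an open subset of the common domain.

\begin{lemma}\label{cover}
Assume that for every $y$ and all data $v_1,\dots,v_r$ defined at $y$, where $r\geq0$, there are data $v'_1,\dots,v'_r,w$ defined at $y$ such that, at $y$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $v_i'\sim v_i$, and $v_i\sim v_j$ implies $v'_i\sim v_j$ and $v'_i\sim v'_j$;
\item $v'_i\sim w$ for all $i$.
\end{enumerate}
Then there are finitely many data, and open subsets of their domains covering $Y$, such that any two of the data are compatible on the overlap of their subsets.
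\end{lemma}
\begin{proof}
Let $\mc V$ be the discrete set of data. Let $\mc X_p\subset\mc V^{p+1}\times Y$ be the open subset of tuples that are defined and pairwise compatible at $y$. By \cite[Proposition 2.8]{GRW18}, the map $|\mc X_\bullet|\to Y$ is a Serre microfibration.

A sphere in a fiber involves only finitely many vertices $v_i$. By (a), the usual triangulation of a prism gives a homotopy that replaces each $v_i$ by $v_i'$. By (b), the resulting sphere can be coned off to $w$. So the fibers are weakly contractible. By \cite[Lemma 2.2]{Wei05} the map is then a Serre fibration, and it has a section. By compactness the section involves finitely many data. For each of them, take the set on which its barycentric coordinate is positive.
\end{proof}

\section{From Lagrangians to odd-dimensional bundles}\label{sec:lag}

From now on $q\geq3$. A \emph{Lagrangian} of a $2q$-manifold $M$, closed or bounded by a sphere, is a subspace $\Lambda=\Lambda^\perp$ of $H_q(M;\Q)$. Let $\mc L$ be the moduli space of simply connected elements of $\mc E(D^{2q-1})$ equipped with a Lagrangian. It is an algebra over the little $2q$-cubes operad.

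\begin{thm}\label{lag}
For $j\geq2$, the composite
\[
\pi_j\Omega B\mc L\longrightarrow\pi_j\MT(2q)\xrightarrow{s}\pi_{j-1}\MT(2q+1)
\]
has image in $R_{j-1}(2q+1)$.
\end{thm}

The proof is completed at the end of the section.

\subsection{Displaceable halves}
Call a $2q$-manifold $U$ \emph{special} if it has a handle decomposition with one $0$-handle, no $1$-handles and no handles of index greater than $q$, in which every $q$-handle is a cellular cycle. Choose a corresponding Morse--Smale flow. The \emph{core} $\Gamma\subset U$ is the union of the descending cells. The flow shrinks $U$ into any neighborhood of $\Gamma$, and its reverse carries $U-\Gamma$ to the boundary.

\begin{lemma}\label{displace}
Let $U$ be special, let $X$ be a simply connected $2q$-manifold, and let $e,e_1,\dots,e_r\colon U\to\inter X$ be embeddings. Suppose that the cores $e_i(\Gamma)$ are pairwise in general position, and that $e_*H_q(U)$ is orthogonal to every $e_{i*}H_q(U)$. Then $e$ is isotopic to an embedding that misses all the $e_i(\Gamma)$.
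\end{lemma}
\begin{proof}
Put $e(\Gamma)$ in general position. Then any two of the cores meet in finitely many transverse intersection points of $q$-cells, and there are no triple points. Each $q$-cell is completed to a cycle by a chain in the $(q-1)$-skeleton of its core, and this skeleton misses the other cores. The algebraic intersection number of a $q$-cell of $e(\Gamma)$ with a $q$-cell of $e_i(\Gamma)$ is therefore a homological one, and it vanishes.

Pair the intersection points of two such cells, and choose Whitney arcs avoiding all other intersection points. Since $X$ is simply connected and $q\geq3$, there are Whitney discs whose interiors miss all the cores. The Whitney moves give an isotopy of $e$ after which $e(\Gamma)$ misses every $e_i(\Gamma)$. Now shrink $U$ towards $\Gamma$.
\end{proof}

\begin{lemma}\label{self}
Let $U$ be special with zero intersection form, and let $U^+$ be $U$ with an outer collar attached. Then the inclusion $U\subset U^+$ is isotopic to an embedding into $U^+-U$. The monoid $\mc E(U)$ is homotopy commutative.
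\end{lemma}
\begin{proof}
By Lemma~\ref{displace} we can move $U$ off $\Gamma$, and the reverse flow then pushes it into the collar. Hence $U$ has two self-embeddings with disjoint images, each isotopic to the identity. Extending cobordisms by products along either one gives a self-map of $\mc E(U)$ that is homotopic to the identity. Cobordisms with disjoint supports commute up to homotopy, since they can be slid past each other.
\end{proof}

\begin{lemma}\label{split}
Let $M$ be a closed simply connected $2q$-manifold with a Lagrangian $\Lambda$. Then $M=U\cup_\partial U'$, where $U$ and $U'$ are special and both $H_q(U)$ and $H_q(U')$ map into $\Lambda$. In particular, both have zero intersection form.
\end{lemma}
\begin{proof}
Choose a handle decomposition with one handle in each of the indices $0$ and $2q$, and none in the indices $1$ and $2q-1$. The cellular $q$-cycles whose rational class lies in $\Lambda$ form a direct summand $\widetilde\Lambda$ of the group of $q$-chains. It contains all boundaries. After handle slides, $\widetilde\Lambda$ is spanned by some of the $q$-handles. Let $U$ be the union of these handles and those of lower index. It is special, and the image of $H_q(U)$ spans $\Lambda$.

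Give the complement $U'$ the dual decomposition. Its $q$-handles are cycles, because the boundaries of the $(q+1)$-handles of $M$ lie in $\widetilde\Lambda$. So $U'$ is special. The image of $H_q(U')$ is orthogonal to that of $H_q(U)$, and so lies in $\Lambda^\perp=\Lambda$.
\end{proof}

\subsection{Surgery along a Lagrangian}
We write $Y^+$ for the plus construction with respect to the maximal perfect subgroup.

\begin{prop}\label{plus}
Let $E\to Y$ be a bundle of closed simply connected $2q$-manifolds over a compact connected manifold, with a locally constant family of Lagrangians. Let $a\colon Y^+\to\Omega^\infty\MT(2q)$ extend its Pontryagin--Thom map. Then $sa_*(\pi_jY^+)\subseteq R_{j-1}(2q+1)$ for $j\geq2$.
\end{prop}
\begin{proof}
Let $(M,\Lambda)$ be a fiber, and split it as in Lemma~\ref{split}. Put $X=E\sqcup(Y\times\overline U)$. Its fiberwise boundary is $\partial\overline U=\partial U'$, so $\R\times X$ is a long family with $P=U'$. Closing it up gives $\R\times(E\sqcup(Y\times\overline M))$. Its class is therefore a translate of $sa|_Y$.

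A datum consists of a local trivialization $\psi\colon O\times M\to E|_O$ preserving the Lagrangians, and an embedding $e\colon U\to\inter U$ isotopic to the identity. It gives a fiberwise embedding $\psi|_U\sqcup e$ of $Q=U\sqcup\overline U$ in $X|_O$. Two data are compatible at $y$ if these embeddings have disjoint images there. Regard $Z=U\times[0,1]$ as a cobordism from $Q$ to $Q'=\partial U\times[0,1]$. Replacing $Q$ by $Q'$ turns $X_y$ into
\[
\psi_y(U')\ \cup\ \partial U\times[0,1]\ \cup\ \big(\overline U-\inter e(\overline U)\big).
\]
This is $U'$ with a collar attached. So the surgered bundle is trivialized as $O\times U'$, relative to the boundary.

We check the hypotheses of Lemma~\ref{cover}. By isotopy extension and local triviality, any embedding $Q\to\inter X_y$ isotopic to that of a datum again comes from a datum. Given $v_1,\dots,v_r$, use Lemma~\ref{self} to find an isotopic copy $v_i'$ of $v_i$ in a thin outer collar of its image. If the collars are thin enough, condition (a) holds. Perturb the $v'_i$ so that their cores are in general position. In $E_y$ all these copies of $U$ have homology in the Lagrangian, and in $\overline U$ the intersection form vanishes. So Lemma~\ref{displace}, applied in each of the two components, gives a datum $w$ that misses the cores of all the $v_i'$. Shrinking the $v_i'$ towards their cores gives (b) and preserves (a).

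Now apply Lemmas~\ref{cover} and~\ref{slab}, with any disjoint intervals. The good levels are cuts by $U'$, and finitely many of them cover $Y$. So a translate of $sa|_Y$ lifts to $B\mc E(U')$.

By Lemma~\ref{self}, the monoid $\mc E(U')$ is homotopy commutative. In particular $\pi_1B\mc E(U')$ is abelian, and the lift extends over $Y^+$. The extension lifts the same translate of $sa$, because $Y\to Y^+$ is acyclic and the target is an infinite loop space. Thus $sa_*(\pi_jY^+)$ lies in the image of $\pi_{j-1}\Omega B\mc E(U')$. The group completion theorem \cite{McS} gives a homology equivalence from a telescope of copies of $\mc E(U')$ to $\Omega B\mc E(U')$, and Lemma~\ref{bordism} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lag}]
By \cite{RW}, a component $X$ of a telescope of copies of $\mc L$ has an acyclic map to $\Omega_0B\mc L$. We claim that each commutator in $\pi_1X$ lies in a finitely generated perfect subgroup.

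Let $a,b\in G=\pi_1(\mc L,N)$. The little cubes action gives a homomorphism $G\wr\Sigma_5\to\pi_1(\mc L,N^{\natural5})$. So, up to conjugation, the map $G\to\pi_1X$ extends from the first factor to $G\wr\Sigma_5$. For $g\in\{a,b\}$ and $i\ne l$, let $g_{il}\in G^5$ have $g$ in position $i$, $g^{-1}$ in position $l$, and $1$ elsewhere. These elements and $A_5$ generate a perfect group, because the $g_{il}$ are all conjugate under $A_5$ and $g_{12}g_{23}=g_{13}$. This group contains $[a_{12},b_{13}]=([a,b],1,1,1,1)$, which proves the claim.

Perfectness of a finitely generated group is expressed by finitely many relations. So each such subgroup is the image of a perfect subgroup of $\pi_1Y$, for some finite connected subcomplex $Y$ of a CW model of $X$. Hence the filtered homotopy colimit of the spaces $Y^+$ has abelian fundamental group. It receives an acyclic map from $X$, so it is $\Omega_0B\mc L$. Every class in $\pi_j\Omega B\mc L$ therefore comes from some $\pi_jY^+$.

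The complex $Y$ maps to a finite stage of the telescope. Thicken it to a compact manifold, cap off the fibers of the resulting bundle with discs, and apply Proposition~\ref{plus}.
\end{proof}

\section{From Grothendieck--Witt theory to Lagrangians}\label{sec:gw}

Let $\mc A$ be the groupoid of $(-1)^q$-symmetric forms over $\Z$ that are isometric to a sum of hyperbolic planes. Let $\mc P$ be the groupoid of finitely generated free abelian groups. We regard both as $E_\infty$-spaces under direct sum. For $j\geq2$ put $GW_j=\pi_j\Omega B\mc A$. This is $\pi_j$ of $BO_{\infty,\infty}(\Z)^+$ for even $q$, and of $BSp_\infty(\Z)^+$ for odd $q$. The hyperbolic functor $\Hyp\colon\mc P\to\mc A$ induces $\hyp\colon K_j(\Z)\to GW_j$.

Let $\mc G$ be the moduli space of simply connected $N\in\mc E(D^{2q-1})$ equipped with a full lattice $H(N)\subset H_q(N;\Q)$ on which the intersection form belongs to $\mc A$. Then $H\colon\mc G\to\mc A$ is a map of algebras over the little $2q$-cubes operad.

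\begin{thm}\label{gw}
Let $j\geq2$ and $z\in\pi_j\Omega B\mc G$. If $H_*z$ lies in the image of $\hyp$, then the image of $z$ in $\pi_j\MT(2q)$ lies in the image of $\pi_j\Omega B\mc L$.
\end{thm}

The proof occupies the next three subsections. The hypothesis provides a form at each cut of a long family representing $z$. We cancel this form by surgery on a link, and the pieces between the new cuts then acquire Lagrangians.

\subsection{Forms at the cuts}
The map $H\perp\Hyp\colon\mc G\times\mc P\to\mc A$ is a map of $E_2$-algebras and is surjective on $\pi_0$. So the bar construction $\mc D=B(\mc A,\mc G\times\mc P,*)$ is a connected $H$-space. The monoid $\mc A$ acts on it by translations, hence by equivalences, with homotopy orbits $B(\mc G\times\mc P)$. This gives a fiber sequence
\[
\mc D\longrightarrow B\mc G\times B\mc P\longrightarrow B\mc A.
\]
If $H_*z=\hyp(\omega)$, then $(z,-\omega)$ lifts to a map $Y=S^{j+1}\to\mc D$. By Section~\ref{sec:cuts}, this map is described by the following data.
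\begin{itemize}
\item A long family $W$ over $Y$, with cuts $(O_i,a_i)$ by discs and with pieces in $\mc G$. Its class is the image of $z$. There are disjoint intervals around the $a_i$ such that $W$ is cylindrical over $O_i$ in the $i$th interval.
\item Local systems $A_i$ with values in $\mc A$ over $O_i$.
\item For $a_i<a_{i'}$, local systems $\Pi_{ii'}$ with values in $\mc P$ over $O_i\cap O_{i'}$, and isometries
\[
A_{i'}\cong A_i\perp H(W|_{[a_i,a_{i'}]})\perp\Hyp(\Pi_{ii'}).
\]
These are compatible with composition.
\end{itemize}
The forms $A_i$ defined at a point $y$ are thus nested, and we write $\langle\,,\rangle$ for the form on the largest one. Put $D=D^{2q-1}$. Taking a boundary connected sum, we place a trivial strip $Y\times\R\times D$ beside $W$. This does not change the class. All surgeries will take place in the strip.

\subsection{Surgery along links}
For disjoint oriented framed $(q-1)$-spheres $c,c'$ in $D$, let $\lk(c,c')$ be the intersection number of the corresponding classes in the trace of the surgery on them. Up to a universal sign this is their linking number. We define $\lk(c,c)$ in the same way; it is the linking number of $c$ with its framing push-off.

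Let $Q_g\subset\inter D$ be a tubular neighborhood of $g$ separated, zero-framed Hopf links. Its matrix $\lk$ is hyperbolic of rank $2g$. Let $Z_g$ be the trace of the surgery on $Q_g$, with a Morse height function that has one critical point of index $q$ for each component. This surgery turns $D$ into a disc, and we fix an identification of that disc with $D$ relative to the boundary.

A datum $v$ consists of
\begin{itemize}
\item a cut $i(v)$ and an open set $O\subset O_{i(v)}$;
\item a smooth map $\psi\colon O\to\Diff_\partial(D)$, which gives a family of framed links $\psi_y(Q_g)$;
\item a trivialization $\phi$ of $A_{i(v)}|_O$ by a basis $\phi(c)$ indexed by the components of the link, such that
\begin{equation}\label{link}
\lk(c,c')=-\langle\phi(c),\phi(c')\rangle.
\end{equation}
\end{itemize}
Data exist near every point, since the $A_i$ are hyperbolic. Two data are compatible at $y$ if their thickened links are disjoint there, and \eqref{link} also holds for $c$ in the first link and $c'$ in the second.

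We check the hypotheses of Lemma~\ref{cover}. Let $v_i'$ be a nearby framing push-off of $v_i$, with the same basis. Then (a) holds. After a small perturbation the spheres of all the $v_i'$ are pairwise disjoint, since $2(q-1)<2q-1$. Take any datum $w$ whose spheres are disjoint from these. We can push a sphere $c$ of $w$ once through a sphere $c'$ of some $v_i'$, along an arc that avoids everything else. This is an isotopy of the link of $w$. It changes $\lk(c,c')$ by either chosen sign, and it changes no other linking number. Finitely many such moves achieve \eqref{link}. Shrinking the tubular neighborhoods then gives (b).

Apply Lemmas~\ref{cover} and~\ref{slab} to the strip, choosing $I_v$ inside the cylindrical interval of the cut $i(v)$. The good levels of the modified strip are trivialized discs. So they are cuts of the whole modified family, which has the same class as $W$. Choose finitely many of them, with distinct heights, that cover $Y$. For a good level $b$ of type $v$, put $A_b=A_{i(v)}\otimes\Q$. We record two facts.
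\begin{enumerate}[label=(\Alph*)]
\item The elements $\phi(c)$, for $c$ in the link of $v$, form a basis of $A_b$.
\item If the slab of $w$ meets $(-\infty,b]$, then $\phi(c)\in A_b$ for all $c$ in the link of $w$.
\end{enumerate}
For (B), note that $\inf I_w<b\in I_v$. So $I_w$ equals or precedes $I_v$, and $a_{i(w)}\leq a_{i(v)}$.

\subsection{The Lagrangians}
Fix $y$, and let $Z$ be the fiber of the modified strip. Homology has rational coefficients in this subsection. All critical points of $Z$ have index $q$, so the pieces between good levels are simply connected. Since good levels are discs, $H_q(Z)$ splits orthogonally along them, into nondegenerate summands.

Each component $c$ of a link whose slab is present gives two classes in $H_q(Z)$. The class $x_c$ is represented by the core of the lower handle of $c$, continued vertically to a level below all slabs and closed off by a chain in that level. This makes sense because the slabs have disjoint supports. The class $m_c$ is represented by the cocore of this handle, its mirror image, and the cylinder between them. By \eqref{link},
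\begin{equation}\label{gram}
x_c\cdot x_{c'}=-\langle\phi(c),\phi(c')\rangle,\qquad m_c\cdot m_{c'}=0,\qquad x_c\cdot m_{c'}=\pm\delta_{cc'},
\end{equation}
where the first formula is used for slabs that start below some good level.

Let $b$ be a good level. Then $H_q(Z_{\leq b})$ has a basis consisting of the $x_c$ for the slabs that meet $(-\infty,b]$, and the $m_c$ for the slabs that lie entirely below $b$. Indeed, the number of these classes is the number of critical points below $b$, and their Gram matrix is nonsingular by \eqref{gram} and (A).

Now let $b<b'$ be good levels. Let $F$ be the vector space whose basis is the set of components of the slabs that meet $[b,b']$, and extend $x$ and $\phi$ linearly to $F$. By (B), $\phi(F)\subseteq A_{b'}$. Write $A_{b'}=A_b\perp A_{[b,b']}$, and put
\[
F^0=\{u\in F:\phi(u)\in A_{[b,b']}\},\qquad \Lambda_{[b,b']}=\{(x(u),\phi(u)):u\in F^0\}.
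\]

\begin{lemma}\label{graph}
The subspace $\Lambda_{[b,b']}$ is a Lagrangian of $H_q(Z_{[b,b']})\perp A_{[b,b']}$. It is locally constant in $y$, and $\Lambda_{[b,b'']}=\Lambda_{[b,b']}\oplus\Lambda_{[b',b'']}$ for good levels $b<b'<b''$.
\end{lemma}
\begin{proof}
For $u\in F^0$ the class $x(u)$ lies in $H_q(Z_{\leq b'})$. It is orthogonal to each basis element $x_c$ of $H_q(Z_{\leq b})$, by \eqref{gram} and (B). It is orthogonal to each basis element $m_c$, since those components do not occur in $F$. Hence $x(u)\in H_q(Z_{[b,b']})$. The subspace $\Lambda_{[b,b']}$ is isotropic by \eqref{gram}.

The map $x$ is injective on $F$. By (A), the composite of $\phi$ with the projection $A_{b'}\to A_b$ is surjective. So
\[
\dim\Lambda_{[b,b']}=\dim F-\dim A_b.
\]
Each basis element of $F$ contributes two critical points to $Z_{[b,b']}$, except that we lose the lower handles of the slab through $b$ and the upper handles of the slab through $b'$. Thus
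\[
\dim H_q(Z_{[b,b']})=2\dim F-\dim A_b-\dim A_{b'}.
\]
Adding $\dim A_{[b,b']}=\dim A_{b'}-\dim A_b$ gives twice the dimension of $\Lambda_{[b,b']}$, as required.

As long as $b$ and $b'$ remain good, no slab enters or leaves $[b,b']$, and the classes $x_c$ and $\phi(c)$ are locally constant. Finally, $\Lambda_{[b,b']}$ and $\Lambda_{[b',b'']}$ are contained in $\Lambda_{[b,b'']}$ by definition, and their dimensions add up to its dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gw}]
The piece of the modified family between $b$ and $b'$ is the simply connected manifold $N=Z_{[b,b']}\natural W_{[b,b']}$. We have
\[
H_q(Z_{[b,b']})\perp A_{[b,b']}=H_q(N)\perp\Hyp(\Pi)\otimes\Q,
\]
where $\Pi$ is the group attached to the corresponding cuts of $W$, and $\Pi=0$ if these cuts coincide. Put $\Pi_\Q=\Pi\otimes\Q$. The image of $\Lambda_{[b,b']}\cap\Pi_\Q^\perp$ in $\Pi_\Q^\perp/\Pi_\Q=H_q(N)$ is a Lagrangian of $N$. By Lemma~\ref{graph}, it is locally constant and compatible with composition. So the good levels lift the class of $W$ to a map $S^{j+1}\to B\mc L$.
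\end{proof}

\section{The signature and the even-dimensional case}\label{sec:proof}

We keep $q\geq3$ and $j\geq2$.

\subsection{Reduction to Grothendieck--Witt groups}

\begin{lemma}\label{onto}
The map $\pi_j\Omega B\mc G\to\pi_j\MT(2q)$ is surjective.
\end{lemma}
\begin{proof}
Take a nullbordant $M$ in Theorem~\ref{grw}, and let $X$ be the telescope there. The manifolds $N\natural W_{g,1}$ are simply connected. Their intersection forms on $H_q/\mathrm{torsion}$ are unimodular, with signature zero. If such a form is skew-symmetric, or symmetric and even, then it lies in $\mc A$, and we take it as the lattice.

Otherwise the form is $\langle1\rangle\perp\langle-1\rangle$ plus hyperbolic planes. Let $e,f$ be the basis of the first two summands. The sublattice of vectors of even square is contained in exactly two even unimodular lattices, obtained by adjoining $(e+f)/2$ or $(e-f)/2$. Both lie in $\mc A$. The choice of one of them defines a double cover of $B\Diff_\partial(N\natural W_{g,1})$, which is compatible with stabilization and maps to $\mc G$.

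In either case there is a connected cover $\widetilde X\to X$ of degree at most two such that $\widetilde X\to\Omega_0^\infty\MT(2q)$ factors through $\Omega B\mc G$. Since the map from $X$ is acyclic, $\widetilde X$ is pulled back from a cover of $\Omega_0^\infty\MT(2q)$. That cover is $\widetilde X^+$, and the map $\widetilde X\to\Omega B\mc G$ extends over it. As $j\geq2$, the lemma follows.
\end{proof}

\begin{lemma}\label{alg}
The group $GW_j$ is finitely generated. It has rank one if $4\mid j+2q$, and rank zero otherwise. Twice any torsion element lies in the image of $\hyp$.
\end{lemma}
\begin{proof}
For $j\geq2$, the quadratic and symmetric Grothendieck--Witt groups of $\Z$ agree \cite[Theorem 3]{CDH}. So $GW_j$ is the classical symmetric or symplectic group, and these are tabulated in \cite[\S3.2]{CDH}, building on \cite{BK}. The table gives the ranks, and it shows the following about the $2$-primary torsion subgroup. It has exponent at most $2$ unless $j\equiv3\pmod4$. In that case its order is at most that of the cyclic group $K_j(\Z)_{(2)}$; see \cite[\S VI.10]{Weibel} for the latter.

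After inverting $2$, the cokernel of $\hyp$ is $L_{j+2q}(\Z)[\frac12]$ \cite[Theorem 1]{CDH}, which is torsion-free. So all odd torsion lies in the image of $\hyp$.

It remains to treat the $2$-primary part for $j\equiv3\pmod4$. The image of $\pi_j^s$ in $K_j(\Z)$ contains an element of order $4$ \cite{Qui}. The duality involution fixes this image, since permutation modules are self-dual. So it acts on $K_j(\Z)_{(2)}$ as multiplication by some $m\equiv1\pmod4$. The composite of $\hyp$ with the forgetful map is multiplication by $1+m$, whose image has index two. Therefore the image of $\hyp$ has index at most two in $(GW_j)_{(2)}$.
\end{proof}

\begin{prop}\label{two}
If $y\in\pi_j\MT(2q)$ has signature zero, then $2s(y)\in R_{j-1}(2q+1)$.
\end{prop}
\begin{proof}
Lift $y$ to $z\in\pi_j\Omega B\mc G$ by Lemma~\ref{onto}. We claim that $H_*z$ is torsion. By Lemma~\ref{alg} we may assume that $4\mid j+2q$.

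The twisted signature of a local system of forms over a closed $j$-manifold is a bordism invariant. Since the plus construction does not change bordism groups, it defines a homomorphism $\sigma\colon GW_j\to\Z$. By Meyer's theorem \cite{Mey}, the signature of the total space of a bundle is, up to sign, the twisted signature of its middle homology. So the signature on $\pi_j\Omega B\mc G$ is $\pm\sigma H_*$.

Every component of the Hirzebruch $L$-class is nonzero already on $BSO(2)$, so the signature is nonzero on $\pi_j\MT(2q)$. By Lemma~\ref{onto}, $\sigma\neq0$. Since $GW_j$ has rank one, the kernel of $\sigma$ is torsion. This proves the claim.

Now $H_*(2z)$ lies in the image of $\hyp$ by Lemma~\ref{alg}. By Theorem~\ref{gw}, the class $2y$ comes from $\pi_j\Omega B\mc L$, and Theorem~\ref{lag} completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{real}]
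Write $n=2q+1$. Let $\bar x$ be obtained from $x$ by reversing the orientation of $V$. A reflection of $\epsilon$ identifies $\overline V\oplus\epsilon$ with $V\oplus\epsilon$ as oriented bundles, and it changes the stable isomorphism by a reflection. Hence $s(\bar x)=-s(x)$. By \eqref{gen}, the class $x+\bar x$ lies in the image of $\beta$, and so in $R_k(n)$.

Since $n$ is odd, $-1\colon V\to\overline V$ preserves orientations. So orientation reversal on $BSO(n)$ is homotopic to the identity, and $t(\bar x)=t(x)$. By \eqref{gen} again, $x-\bar x=s(y)$ for some $y\in\pi_{k+1}\MT(2q)$, and $y$ has signature zero. By Proposition~\ref{two},
\[
4x=2(x+\bar x)+2s(y)\in R_k(n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(ii)}]
Let $n=d-1$, which is odd. The total space of a bundle with odd-dimensional fibers has signature zero \cite{Mey, Eb13}. So the signature is defined on the group \eqref{C}. It is evaluation on a component of the $L$-class of $BSO(n)$, so it is nonzero exactly when $n\geq3$ and $4\mid n+k+1$.

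By \cite[Theorem B]{Eb11}, the only classes in $H^{>n}(BSO(n);\Q)$ whose fiber integrals vanish on all bundles of closed $n$-manifolds are the linear combinations of components of the $L$-class. Dually, $R_{k+1}(n)\otimes\Q$ is the kernel of the signature. So the finitely generated group $T_k(d)$ is finite. For $d\geq8$, it is annihilated by $4$ by Theorem~\ref{real}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{closed}]
The difference of the two classes in $\pi_k\MT(d)$ is killed by $t$. So it equals $s(x)$ for some $x\in\pi_{k+1}\MT(d-1)$, and $[E]-[E']$ is the class of $x$ in $C_k(d)$. Up to sign, the signature of $x$ is $\sign(E)-\sign(E')$. Now apply parts (i) and (ii) of Theorem~\ref{main}.
\end{proof}

\section{$K_1$-classes and the de Rham invariant}\label{sec:k1}

Let $d=4l$. The de Rham invariant of a closed $(4l+1)$-manifold $E$ is the Stiefel--Whitney number $w_2w_{4l-1}[E]$. It is the parity of the exponent of $2$ in the order of $\operatorname{Tors}H^{2l+1}(E;\Z)$ \cite{LMP}. In this form it is a cobordism invariant of $(4l+1)$-dimensional symmetric Poincar\'e complexes over $\Z$, and so it is unchanged by algebraic surgery \cite[\S\S4, 7]{Ran}.

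\begin{lemma}\label{derham}
If $\pi\colon E\to\Sigma$ is an oriented bundle of closed $(4l-1)$-manifolds over a closed oriented surface, then $w_2w_{4l-1}[E]=0$.
\end{lemma}
\begin{proof}
The Poincar\'e complex of $E$ is obtained by taking derived global sections of $\mathscr C=R\pi_*\Z$, with its fiberwise symmetric form $\mathscr C\otimes\mathscr C\to\Z[1-4l]$. Let $\mathscr I=\tau_{\leq2l-1}\mathscr C$. The complex $\mathscr I\otimes\mathscr I$ has cohomology in degrees at most $4l-2$, so its space of maps to $\Z[1-4l]$ is contractible. The symmetric form therefore vanishes coherently on $\mathscr I$, and we can perform algebraic surgery on $\mathscr I$.

By fiberwise duality, the result is $\mathscr T[-2l]$, where $\mathscr T$ is the self-dual local system of finite groups $\operatorname{Tors}R^{2l}\pi_*\Z$. The degree $2l+1$ cohomology of its global sections is $H^1(\Sigma;\mathscr T)$. We may assume that $\Sigma$ is connected, and then
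\[
|H^1(\Sigma;\mathscr T)|=|H^0(\Sigma;\mathscr T)|\cdot|H^2(\Sigma;\mathscr T)|\cdot|\mathscr T|^{-\chi(\Sigma)}.
\]
The first two factors are equal by duality, and $\chi(\Sigma)$ is even. So this order is a square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(iii)}]
Since $d+1$ is odd, $T_1(d)=C_1(d)=\pi_2\MT(d-1)/R_2(d-1)$. By Lemma~\ref{derham}, the de Rham invariant defines a homomorphism $T_1(d)\to\Z/2$. We show that it is onto.

The manifold $E=SU(3)/SO(3)\times\CP^{2l-2}$ has nonzero de Rham invariant. Its Euler characteristic is zero, so by \eqref{gen} its class in $\pi_0\MT(d+1)$ is $s(x')$ for some $x'\in\pi_1\MT(d)$. The group $\pi_1^s(BSO(d)_+)\cong\Z/2$ is generated by $t(\eta\cdot[\CP^{2l}])$, because $\chi(\CP^{2l})$ is odd. The underlying oriented manifold $S^1\times\CP^{2l}$ of this class bounds. Adding the class to $x'$ if necessary, we may therefore assume that $t(x')=0$, without changing the de Rham invariant. Then $x'=s(x)$ for a class $x\in\pi_2\MT(d-1)$ whose de Rham invariant is nonzero.
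\end{proof}

\end{document}
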